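# The spectral gap of Kac's walk with an arbitrary schedule

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any sequence of sets of coordinates and apply independent Haar-distributed orthogonal or unitary matrices to them in the given order. We prove that the resulting measure on $SO(n)$ or $U(n)$ has norm at most $\max(s,1/n)^c$ in every nontrivial irreducible representation. Here $s$ is the second singular value of the $n\times n$ matrix that transports a single particle, and $c>0$ is an absolute constant. Thus, for every schedule, the spectral gap on the whole group has the same order as the one-particle gap.

**Keywords:** Kac's walk; spectral gap; systematic scan; random butterfly matrices; linear optical networks; Casimir operator

**Contents**

Introduction
1. The second moment principle
2. A toy example: one circle in $SO(3)$
3. Networks of rotations
4. Fourth moments
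5. Representations of low level
6. Representations of high level
7. The spectral gap

References

## Introduction

Kac's walk builds a random orthogonal matrix out of random rotations of pairs of coordinates [Ka], [H]. If each pair is chosen uniformly at random, the spectral gap is known exactly, thanks to symmetry. In many uses of such products, however, the pairs are prescribed in advance. They form a brickwork in an optical interferometer, and a butterfly in numerical linear algebra. This paper determines the order of the spectral gap for all schedules at once.

We begin with the setting and the result.

**Networks.** Let $G$ be $SO(n)$ with $n\ge3$, or $U(n)$ with $n\ge2$. A *network* $\mathcal N=(B_1,\dots,B_m)$ is a sequence of subsets of $\{1,\dots,n\}$, each of size at least 2. Its *output* is $U=U_m\cdots U_1$, where the $U_t$ are independent and $U_t$ is Haar-distributed in the subgroup acting on the coordinates in $B_t$. Set
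$$\Lambda(\mathcal N)=\sup_\pi\|\mathbb E\,\pi(U)\|,$$
where $\pi$ ranges over the nontrivial irreducible representations of $G$. This is the norm of the corresponding Markov operator on the functions of mean zero in $L^2(G)$. We call $1-\Lambda$ the spectral gap.

**The one-particle walk.** Send a particle through the network. At step $t$, if it lies in $B_t$, it moves to a uniform point of $B_t$. The transition matrix of this walk is $P(i,j)=\mathbb E|U_{ij}|^2$. Let $s(\mathcal N)$ be its norm on the vectors with zero sum.

**The result.** We prove in Theorem 7.1 that, with an absolute constant $c>0$,
$$s(\mathcal N)\ \le\ \Lambda(\mathcal N)\ \le\ \max\bigl(s(\mathcal N),\,1/n\bigr)^{c}. \tag{0.1}$$
In particular, $1-\Lambda$ and $1-s$ agree up to an absolute factor. Nothing is assumed about the length of the network, the sizes of the blocks, or their order. The term $1/n$ is needed: the butterfly has $s=0$, while its $\Lambda$ lies between two negative powers of $n$.

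**Earlier work.** For uniformly random pairs, the gap was found by Janvresse [J], Maslen [M], and Carlen, Carvalho and Loss [CCL].

For blocks chosen independently with arbitrary weights, Alon and Puder [AP] conjectured that the gap on $U(n)$ equals that of a two-particle system. This is an analogue of Aldous' conjecture for permutations, proved in [CLR]. They established it when the weights depend only on the size of the block, and when all blocks have size at least $n-1$. Caputo, Quattropani and Sau [CQS] proved the corresponding identity for the energies of a single vector, and left the whole group open.

For prescribed schedules, the closest result we know is that of Shou, Iosue, Wang, Galitski and Gorshkov [S+]. They prove Wasserstein convergence on $U(n)$, and hence convergence of moments. Their depth bound is the sum of a mixing time and a meeting time of the particle, multiplied by $n$ and a logarithm. For moments, (0.1) removes both the factor $n$ and the meeting time. For the butterfly, Shou and Gorshkov [SG] proved rapid mixing of one column.

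The usual way to compare prescribed and random schedules is the detectability lemma [AAV]. It loses a factor that grows with the number of gates failing to commute with a given one, so it does not give (0.1). Gaps that are uniform in the representation are also known for certain circuits on qubits; see [BH].

**The method.** Averaging over a network preserves the filtration of the enveloping algebra by degree. We use only its finite-dimensional part of degree at most four.

In a given representation we find a quadratic element $Z$ that is annihilated by the averaging, although its typical value is large. If the variance of $Z$ is small, Chebyshev's inequality bounds the norm. This variance has degree four, so it is governed by a bounded number of representations. These, and all other representations of low level, are handled by a martingale estimate for the energies of one vector.

In the orthogonal case, $Z$ is built from the generators of the rotations transported through the network. The same vectors occur in Oliveira's coupling [O] and in the Malliavin matrix of Pillai and Smith [PS].

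**What is not proved.** Our theorem implies the Alon–Puder conjecture up to an absolute factor (Corollary 7.4), but not the exact identity. The constant $c$ that we obtain is very small, and we have not tried to improve it.

**Organization.** In §1 we state the Chebyshev argument for a general compact group, and in §2 we try it on $SO(3)$. In §3 we collect the properties of networks and prove a crude bound that suffices for bounded $n$. The martingale estimate is in §4. It is applied to representations of low level in §5, and the remaining representations are treated in §6. The main theorem and its consequences are in §7.

The letter $C$ denotes absolute constants that may change from line to line.

## 1. The second moment principle

Let $G$ be a compact connected Lie group. Fix an invariant inner product on its Lie algebra $\mathfrak g$ and an orthonormal basis $X_1,\dots,X_N$. Let $\pi$ be a nontrivial irreducible unitary representation. We write
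$$-\sum_\alpha\pi(X_\alpha)^2=\kappa\cdot\mathbf 1,\qquad \varphi(A)=\frac{\operatorname{tr}A}{\dim\pi}.$$
Thus $\kappa>0$ is the Casimir eigenvalue and $\varphi$ is the normalized trace.

**Definition 1.1.** A random element $W\in G$ is *$\varepsilon$-uniform* if
$$\Bigl\|\mathbb E\operatorname{Ad}(W)^{\otimes j}-\int_G\operatorname{Ad}(g)^{\otimes j}\,dg\Bigr\|\le\varepsilon\qquad\text{for } j=2,4 .$$

Let $U,W$ be random elements of $G$, and let $Y_1,\dots,Y_\tau$ be random unit vectors in $\mathfrak g$, where $\tau$ is not random. Put
$$Z=-\sum_{t=1}^\tau\pi(Y_t)^2 .$$
We make two assumptions.

(A1) $W$ is $\varepsilon$-uniform and independent of $(U,Y_1,\dots,Y_\tau)$.

(A2) $\mathbb E[\pi(U)Z]=0$.

**Proposition 1.2.** *Assume (A1) and (A2). For $z>0$ put $R=N\kappa\tau/z$. Then*
$$\|\mathbb E\,\pi(UW)\|^2\le z^{-2}\,\mathbb E\,\varphi\bigl((Z-z)^2\bigr)+\varepsilon(R^2+2R).$$

*Proof.* Step 1. By (A2), $z\,\mathbb E\pi(U)=\mathbb E[\pi(U)(z-Z)]$. Hence, for a unit vector $f$,
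$$z^2\|\mathbb E\pi(UW)f\|^2\le\mathbb E\|(Z-z)\pi(W)f\|^2=\mathbb E\bigl\langle\pi(W)^{-1}(Z-z)^2\pi(W)f,\,f\bigr\rangle. \tag{1.1}$$

Step 2. For $j=1,2$, consider the equivariant linear map on $\mathfrak g^{\otimes 2j}$ given by
$$X_{\alpha_1}\otimes\dots\otimes X_{\alpha_{2j}}\longmapsto(-1)^j\pi(X_{\alpha_1})\cdots\pi(X_{\alpha_{2j}}).$$
There are $N^{2j}$ basis tensors, and $\|\pi(X_\alpha)\|\le\sqrt\kappa$. So this map has norm at most $(N\kappa)^j$, from the Euclidean norm to the operator norm. It sends $T^{\otimes j}$ to $Z^j$, where $T=\sum_tY_t\otimes Y_t$ has norm at most $\tau$.

Step 3. Condition on the $Y_t$. By Step 2 and (A1), replacing $W$ by a Haar-distributed element changes the average of $\pi(W)^{-1}Z^j\pi(W)$ by at most $\varepsilon(N\kappa\tau)^j$ in norm. By Schur's lemma, the Haar average is $\varphi(Z^j)\mathbf 1$. Substituting this into (1.1) gives the claim. ∎

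## 2. A toy example: one circle in $SO(3)$

Let $G=SO(3)$ and let $U$ be a uniform rotation about a fixed axis. Take $\tau=1$ and let $Y_1$ be the generator of these rotations. Then $\mathbb E\pi(U)$ is the projection onto the kernel of $\pi(Y_1)$, so (A2) holds.

In the representation of spin $j$ we have $\kappa=j(j+1)$. The eigenvalues of $Z$ are the squares of $-j,\dots,j$, whence
$$\varphi(Z)=\frac\kappa3,\qquad\varphi(Z^2)=\frac{\kappa(3\kappa-1)}{15}.$$
Take $z=\kappa/3$, so that $R=9$. Proposition 1.2 gives
$$\|\mathbb E\pi(UW)\|^2\le\frac45+99\,\varepsilon\qquad\text{for all } j\ge1.$$
Definition 1.1 involves only the spins $1,2,3,4$. For example, a uniform element of the icosahedral group is $0$-uniform. So information on four representations gives a gap in all of them.

In high dimension we shall use about $n$ generators instead of one. The relative variance $4/5$ will then be replaced by a quantity tending to zero.

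## 3. Networks of rotations

From now on $G$ is $SO(n)$, $n\ge3$, or $U(n)$, $n\ge2$. Let $E_{ij}$ be the matrix units and $X_{ij}=E_{ij}-E_{ji}$. We use the inner product $-\frac12\operatorname{tr}XY$ on $\mathfrak{so}(n)$ and $-\operatorname{tr}XY$ on $\mathfrak u(n)$.

### 3.1. The two operators of a network

For a block $B$, let $G_B\subset G$ be the subgroup acting on the coordinates in $B$. Let $\Pi_B$ be the orthogonal projection onto the $G_B$-invariant vectors of $\pi$. Let $P_B$ be the orthogonal projection of $\mathbb R^n$ that averages the coordinates in $B$. For a network $\mathcal N$ with output $U$, write $\Pi_t=\Pi_{B_t}$ and $P_t=P_{B_t}$. Then
$$\pi(\mathcal N):=\mathbb E\pi(U)=\Pi_m\cdots\Pi_1,\qquad P=P_m\cdots P_1,\qquad s(\mathcal N)=\|P-J\|,$$
where all entries of $J$ equal $1/n$.

Concatenating networks multiplies these operators. Reversing a network replaces them by their adjoints, and its output by $U^{-1}$.

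For a real vector $v$,
$$\mathbb E\bigl[U\operatorname{diag}(v)U^*\bigr]=\operatorname{diag}(Pv). \tag{3.1}$$
Indeed, this holds for one block, and the general case follows by induction. In particular, $\mathbb E|U_{ij}|^2=P(i,j)$.

Traceless real symmetric matrices form a representation of $SO(n)$ without invariant vectors. The same holds for traceless Hermitian matrices and $U(n)$. Therefore (3.1) gives
$$\Lambda(\mathcal N)\ge s(\mathcal N). \tag{3.2}$$

### 3.2. Reduction to pairs

The subgroups $G_{\{i,j\}}$ with $i,j\in B$ generate $G_B$. In finite dimension, the powers of a product of orthogonal projections converge to the projection onto the intersection of their ranges. So we may replace each block by many sweeps through all of its pairs. For fixed $\pi$, this approximates both $\pi(\mathcal N)$ and $P$ as closely as we wish. Hence it suffices to prove the upper bound in (0.1) for networks of pairs. We call the pairs *gates*.

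**Definition 3.1.** A network is *mixing* if it consists of pairs and $s\le1/n$.

If a network of pairs contains a mixing network as a consecutive segment, then it is itself mixing. All entries of its matrix $P$ are then at most $2/n$.

### 3.3. Diagonal symmetries

Let $D$ be the group of diagonal matrices in $G$. It is the maximal torus of $U(n)$, or the group of even sign changes in $SO(n)$. Let $\Pi_D$ be the projection onto the $D$-invariant vectors.

**Lemma 3.2.** *If $s(\mathcal N)<1$, the law of the output is invariant under left and right multiplication by $D$. In particular, $\pi(\mathcal N)=\Pi_D\,\pi(\mathcal N)\,\Pi_D$.*

*Proof.* Conjugation by $d\in D$ preserves the Haar measure of each $G_B$. If $d\in D\cap G_{B_t}$, then
$$dU=(dU_md^{-1})\cdots(dU_{t+1}d^{-1})(dU_t)U_{t-1}\cdots U_1$$
has the same law as $U$. Since $s<1$, the blocks form a connected hypergraph on $\{1,\dots,n\}$, so the groups $D\cap G_{B_t}$ generate $D$. Right invariance follows by reversing the network. ∎

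### 3.4. Highest weights

Let $\lambda$ be the highest weight of $\pi$, and let $\rho$ be the half-sum of the positive roots.

- For $SO(n)$, $\lambda_1\ge\dots\ge\lambda_{r-1}\ge|\lambda_r|$ with $r=\lfloor n/2\rfloor$, and $\rho_j=n/2-j$. Only for even $n$ can $\lambda_r$ be negative.
- For $U(n)$, $\lambda_1\ge\dots\ge\lambda_n$ and $\rho_j=(n+1)/2-j$.

For $U(n)$ we always assume $\sum\lambda_j=0$. Otherwise the center acts nontrivially, and $\pi(\mathcal N)=0$ whenever $s<1$, by Lemma 3.2.

We call $k=\sum|\lambda_j|\ge1$ the *level* of $\pi$. The Casimir eigenvalue is
$$\kappa=\sum_jd_j,\qquad d_j=(\lambda_j+\rho_j)^2-\rho_j^2 .$$

**Lemma 3.3.** *We have $\kappa\ge nk/2$ and $\sum_j|d_j|\le2\kappa$.*

*Proof.* For $SO(n)$, $d_j=\lambda_j^2+|\lambda_j|(n-2j)\ge0$, which gives the second claim. Both $|\lambda_j|$ and $n-2j$ are nonincreasing in $j$. By Chebyshev's sum inequality, $\kappa\ge k+k(n-r-1)\ge nk/2$.

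For $U(n)$ we have $\kappa=\sum\lambda_j^2+\sum_{i<j}|\lambda_i-\lambda_j|$. Since $\sum\lambda_j=0$, we have $\sum_j|\lambda_i-\lambda_j|\ge n|\lambda_i|$ for each $i$. So $\kappa\ge\sum\lambda_j^2+nk/2$. Finally, $\sum|d_j|\le\sum\lambda_j^2+nk\le2\kappa$. ∎

### 3.5. A crude bound

**Proposition 3.4.** *If $\mathcal N$ is mixing, then $\Lambda(\mathcal N)^2\le1-1/(2n)$.*

*Proof.* Put $L_{ij}=-\pi(X_{ij})^2$ for $SO(n)$, and $L_{ij}=\pi(E_{ij})\pi(E_{ji})+\pi(E_{ji})\pi(E_{ij})$ for $U(n)$. These operators are nonnegative. Their sum over $i<j$ is at most $\kappa$, and it equals $\kappa$ on $D$-invariant vectors. For a symmetric matrix $A$ put $\Gamma(A)=\sum_{i<j}A_{ij}L_{ij}$.

Let $B=\{a,b\}$ and $i,j\notin B$. Then:

- $L_{ij}$ and $L_{aj}+L_{bj}$ commute with $G_B$;
- $L_{ab}\Pi_B=\Pi_BL_{ab}=0$;
- $\Pi_BL_{aj}\Pi_B=\Pi_BL_{bj}\Pi_B$, because an element of $G_B$ exchanges the two axes.

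It follows that $\Gamma(P_BAP_B)$ commutes with $\Pi_B$, and that it has the same compression to the range of $\Pi_B$ as $\Gamma(A)$.

Define $A_m=I$ and $A_{t-1}=P_tA_tP_t$. The entries of these matrices lie in $[0,1]$, so $0\le\Gamma(A_t)\le\kappa$. Take a $D$-invariant vector $f_0$, and put $f_t=\Pi_tf_{t-1}$ and $g_t=f_{t-1}-f_t$. Then
$$\langle\Gamma(A_{t-1})f_{t-1},f_{t-1}\rangle=\langle\Gamma(A_t)f_t,f_t\rangle+\langle\Gamma(A_{t-1})g_t,g_t\rangle .$$
Sum over $t$. Since $\Gamma(I)=0$, we get
$$\langle\Gamma(A_0)f_0,f_0\rangle\le\kappa\sum_t\|g_t\|^2=\kappa\bigl(\|f_0\|^2-\|f_m\|^2\bigr).$$
The entries of $A_0=P^{\mathsf T}P$ are at least $1/n-s^2\ge1/(2n)$. So the left side is at least $\kappa\|f_0\|^2/(2n)$. By Lemma 3.2, $D$-invariant vectors suffice to compute the norm. ∎

## 4. Fourth moments

Let a network of pairs act on a unit vector $x$, real for $SO(n)$ and complex for $U(n)$. Consider the *energies*
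$$y_i(t)=|(U_t\cdots U_1x)_i|^2 .$$
At the gate $B_t=\{a,b\}$, the total $S_t=y_a(t-1)+y_b(t-1)$ is split into $\xi_tS_t$ and $(1-\xi_t)S_t$. The fraction $\xi_t$ is independent of the past. It is the squared cosine of a uniform angle for $SO(n)$, and it is uniform on $[0,1]$ for $U(n)$. In both cases
$$\mathbb E\xi_t=\tfrac12,\qquad\operatorname{Var}\xi_t\le\tfrac18 .$$

We use Bonami's two-point inequality [B] with exponent $3/2$. It states that for $u,v\ge0$,
$$\Bigl(\frac{u+v}2\Bigr)^2+\frac12\Bigl(\frac{u-v}2\Bigr)^2\le\Bigl(\frac{u^{3/2}+v^{3/2}}2\Bigr)^{4/3}. \tag{4.1}$$
Put $\delta=(2/n)^{4/3}$.

**Lemma 4.1.** *If the network is mixing, then $\mathbb E\,y_l(m)^2\le\delta$ for every $l$ and every unit vector $x$.*

*Proof.* Let $h_t(i)=(P_m\cdots P_{t+1})(l,i)$, and put
$$\Phi_t=\sum_iy_i(t)\,h_t(i)^{2/3}.$$
We claim that $\mathbb E\Phi_t^2\le\mathbb E\Phi_{t-1}^2$.

Let $B_t=\{a,b\}$. The vectors $h_{t-1}$ and $h_t$ agree outside $B_t$. On $B_t$, the vector $h_{t-1}$ takes the value $\bar h=(h_t(a)+h_t(b))/2$. Hence, for some $K\ge0$ determined by the past,
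$$\Phi_{t-1}=K+S_t\bar h^{2/3},\qquad\Phi_t=K+S_t\eta,\qquad\eta=\xi_th_t(a)^{2/3}+(1-\xi_t)h_t(b)^{2/3}.$$
By (4.1), $\mathbb E\eta^2\le\bar h^{4/3}$. The claim follows from Minkowski's inequality, applied conditionally on the past.

Finally, $\Phi_m=y_l(m)$ and $\Phi_0\le\max_iP(l,i)^{2/3}\le(2/n)^{2/3}$. ∎

**Proposition 4.2.** *Let $n\ge5$, and let $U$ be the output of a concatenation of two mixing networks. For every complex $n\times n$ matrix $F$ with zero trace,*
$$\sum_l\mathbb E\,|(UFU^*)_{ll}|^2\le6\,n^{-1/3}\|F\|_{HS}^2 .$$

*Proof.* The reversed network is also a concatenation of two mixing networks, and $2n\delta\le6n^{-1/3}$. So it suffices to prove that, for any unit vector $x$ and $u=Ux$,
$$\mathbb E|\langle Fu,u\rangle|^2\le2\delta\|F\|^2_{HS}.$$

Step 1. Let $v_i=F_{ii}$ and $y_i=|u_i|^2$. By Lemma 3.2, the law of $u$ is $D$-invariant. Expand $|\langle Fu,u\rangle|^2$ into monomials in $u$ and $\bar u$. Only monomials of the form $y_iy_j$ have nonzero mean; for $SO(n)$ this uses $n\ge5$. By Lemma 4.1 and the Cauchy–Schwarz inequality, $\mathbb Ey_iy_j\le\delta$. Therefore
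$$\mathbb E|\langle Fu,u\rangle|^2\le\mathbb E\Bigl|\sum_iv_iy_i\Bigr|^2+2\delta\sum_{i\ne j}|F_{ij}|^2 .$$

Step 2. Number the gates of the second network by $t=1,\dots,m$, and let $y(0)$ be the energies at its entrance. Put $v^{(m)}=v$ and $v^{(t-1)}=P_tv^{(t)}$. Then $M_t=\sum_iv^{(t)}_iy_i(t)$ is a martingale, with increments
$$M_t-M_{t-1}=S_t\bigl(\xi_t-\tfrac12\bigr)\bigl(v^{(t)}_a-v^{(t)}_b\bigr),\qquad B_t=\{a,b\}.$$
The first network has already been applied, so Lemma 4.1 gives $\mathbb ES_t^2\le4\delta$. Also,
$$|v_a^{(t)}-v_b^{(t)}|^2=2\bigl(\|v^{(t)}\|^2-\|v^{(t-1)}\|^2\bigr).$$
Hence $\sum_t\mathbb E|M_t-M_{t-1}|^2\le\delta\|v\|^2$.

Since $\sum v_i=0$, we have $|M_0|\le\|v^{(0)}\|\le\|v\|/n$. Thus $\mathbb E|M_m|^2\le(\delta+n^{-2})\|v\|^2\le2\delta\|v\|^2$. Together with Step 1, this proves the claim. ∎

## 5. Representations of low level

We realize $\pi$ in a space of tensors of order $k$. For $SO(n)$ the space is $(\mathbb C^n)^{\otimes k}$. For $U(n)$ it is $(\mathbb C^n)^{\otimes k/2}\otimes(\overline{\mathbb C^n})^{\otimes k/2}$. In each case, a tensor product of exterior products of weight vectors provides a highest vector of weight $\lambda$.

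Every weight of a tensor space of order $j$ has $\ell^1$-norm at most $j$. So all its irreducible constituents have level at most $j$. Consequently, every contraction of two slots vanishes on our copy of $\pi$: its tensors are traceless.

**Proposition 5.1.** *Let $n\ge5$, and let $\mathcal N$ be a concatenation of two mixing networks. If $\pi$ has level $k<n$, then*
$$\|\pi(\mathcal N)\|^2\le6k\,n^{-1/3}.$$

*Proof.* By Lemma 3.2, $\|\pi(\mathcal N)f\|^2\le\mathbb E\|\Pi_D\pi(U)f\|^2$. On the tensor space, $\Pi_D$ is the projection onto the span of those basis tensors $e_{i_1}\otimes\dots\otimes e_{i_k}$ that are fixed by $D$.

In such a tensor, $i_1=i_r$ for some $r\ne1$. For $U(n)$, the slot $r$ can be taken among the conjugate factors. For $SO(n)$, the multiplicities of $1,\dots,n$ among the indices all have the same parity. Since $k<n$, one multiplicity is zero, so all are even.

Thus $\Pi_D\le\sum_rQ_r$, where the sum has fewer than $k$ terms and $Q_r$ is the projection onto $\{i_1=i_r\}$.

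Fix $r$ and write $f=\sum_\beta F_\beta\otimes e_\beta$. Here $F_\beta$ occupies the slots $1$ and $r$, and $e_\beta$ runs over the standard basis in the other slots. Viewed as matrices, the $F_\beta$ have zero trace. The group acts on them by conjugation, and it acts unitarily on the other slots. Therefore
$$\|Q_r\pi(U)f\|^2=\sum_\beta\sum_l|(UF_\beta U^*)_{ll}|^2 .$$
By Proposition 4.2, the mean of this is at most $6n^{-1/3}\|f\|^2$. ∎

**Corollary 5.2.** *For all sufficiently large $n$, the output of any concatenation of $144$ mixing networks is $n^{-9}$-uniform.*

*Proof.* The complexifications of $\mathfrak g^{\otimes2}$ and $\mathfrak g^{\otimes4}$ lie in tensor spaces of order at most 8. On each nontrivial constituent, two mixing networks have norm at most $(48n^{-1/3})^{1/2}$. For large $n$ this is at most $n^{-1/8}$. Apply this bound 72 times. ∎

## 6. Representations of high level

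Let $H=X_{12}$ for $SO(n)$ and $H=iE_{11}$ for $U(n)$. Put
$$a=\varphi\bigl(-\pi(H)^2\bigr),\qquad b=\varphi\bigl(\pi(H)^4\bigr).$$

We use Kirillov's character formula [Ki] in the following form. Let $\eta_\xi$ be the value on $H$ of a uniformly random point of the coadjoint orbit through $\xi$. Then, for small real $\theta$,
$$\varphi\bigl(\pi(e^{\theta H})\bigr)=\frac{\mathbb E\exp(i\theta\eta_{\lambda+\rho})}{\mathbb E\exp(i\theta\eta_\rho)}. \tag{6.1}$$

**Lemma 6.1.** *We have $\kappa=\binom n2a$ for $SO(n)$ and $\kappa=n(n+1)a$ for $U(n)$. In both cases*
$$b\le200\,(1+4n/k)\,a^2 .$$

*Proof.* Write $p_j=p_j(\xi)=\sum_i\xi_i^j$.

For $SO(n)$, $\eta_\xi=\langle\Xi v,u\rangle$. Here $(u,v)$ is a uniformly random orthonormal pair, and $\Xi$ is skew-symmetric with eigenvalues $\pm i\xi_j$. Given $v$, the vector $u$ is uniform on the unit sphere of $v^\perp$, and $\Xi v\in v^\perp$. Moreover,
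$$\mathbb E|\Xi v|^2=\frac{2p_2}n,\qquad\mathbb E|\Xi v|^4=\frac{4p_2^2+4p_4}{n(n+2)} .$$
Hence
$$\mathbb E\eta_\xi^2=\frac{2p_2}{n(n-1)},\qquad\mathbb E\eta_\xi^4=\frac{12(p_2^2+p_4)}{(n-1)n(n+1)(n+2)} .$$

For $U(n)$, $\eta_\xi=\sum\xi_j|u_j|^2$, where $u$ is uniform on the complex unit sphere. The vector $(|u_j|^2)$ is uniform on the simplex. For $p_1=0$ this gives
$$\mathbb E\eta_\xi^2=\frac{p_2}{n(n+1)},\qquad\mathbb E\eta_\xi^4=\frac{3p_2^2+6p_4}{n(n+1)(n+2)(n+3)} .$$

In both cases $\eta_\xi$ has mean zero. Its fourth cumulant has the form $A_np_4-A'_np_2^2$, with $0<A_n\le12n^{-4}$ and $A_n'>0$.

By (6.1), the cumulants of a uniformly chosen eigenvalue of $-i\pi(H)$ are the differences of the cumulants of $\eta_{\lambda+\rho}$ and $\eta_\rho$. We have $p_2(\lambda+\rho)-p_2(\rho)=\kappa>0$. This gives the formulas for $\kappa$, and also
$$b-3a^2\le A_n\bigl(p_4(\lambda+\rho)-p_4(\rho)\bigr)=A_n\sum_jd_j(d_j+2\rho_j^2)\le12n^{-4}(4\kappa^2+n^2\kappa).$$
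The last step uses Lemma 3.3 and $|\rho_j|\le n/2$.

Since $\kappa\le2n^2a$, we get $b\le200(a^2+a)$. Finally, $1/a\le2n^2/\kappa\le4n/k$ by Lemma 3.3. ∎

**Lemma 6.2.** *Let $n\ge5$, and let $U$ be the output of a mixing network. There are an integer $\tau\ge n/2$ and random vectors $Y_1,\dots,Y_\tau$, each conjugate to $H$ and depending only on the gates of this network, such that (A2) holds and*
$$\mathbb E\,\varphi(Z^2)\le\tau^2(1+C/n)\,a^2+9\tau b .$$

*Proof for $SO(n)$.* Step 1. Call a gate *final* if it is the last gate containing one of its two coordinates. Every coordinate lies in some gate, so the number $\tau$ of final gates is at least $n/2$.

For a final gate $B_t=\{i,j\}$ put
$$X_t=X_{ij},\qquad Y_t=\operatorname{Ad}(U_{t-1}\cdots U_1)^{-1}X_t .$$
We index the $Y_t$ by the final gates. Then
$$\pi(U)\pi(Y_t)^2=\pi(U_m\cdots U_t)\,\pi(X_t)^2\,\pi(U_{t-1}\cdots U_1).$$
The mean of this contains the factor $\Pi_t\pi(X_t)^2=0$. This proves (A2).

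Step 2. Recall that $L_{ij}=-\pi(X_{ij})^2\ge0$. All the numbers $\varphi(L_{12}L_{ij})$ lie in $[0,b]$, by positivity and the Cauchy–Schwarz inequality. For $\{i,j\}$ disjoint from $\{1,2\}$ they have a common value $\alpha$. Their sum over all pairs is $a\kappa=\binom n2a^2$. Therefore
$$\alpha\le\binom n2\binom{n-2}2^{-1}a^2\le(1+C/n)\,a^2 .$$

Now let $Y=\sum_{i<j}y_{ij}X_{ij}$ be a unit vector. For two different pairs $\{i,j\}$ and $\{i',j'\}$ we have $\varphi(L_{12}\pi(X_{ij})\pi(X_{i'j'}))=0$. Indeed, choose one coordinate lying in exactly one of the pairs, and another lying in neither. Changing these two signs fixes $L_{12}$ and negates the product. Consequently
$$\varphi\bigl(\pi(X_{12})^2\pi(Y)^2\bigr)=\sum_{i<j}y_{ij}^2\,\varphi(L_{12}L_{ij})\le\alpha+b\bigl(|Ye_1|^2+|Ye_2|^2\bigr). \tag{6.2}$$
The same holds with any other pair in place of $\{1,2\}$.

Step 3. Let $t<t'$ be final gates, and put $V=U_{t'-1}\cdots U_{t+1}$. Since $U_t$ commutes with $X_t$, the pair $(Y_t,Y_{t'})$ is conjugate to $(X_t,V^{-1}X_{t'}V)$. By (6.2) and (3.1),
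$$\mathbb E\,\varphi\bigl(\pi(Y_t)^2\pi(Y_{t'})^2\bigr)\le\alpha+b\,q_{tt'},$$
where
$$q_{tt'}=\sum_{i\in B_t}\sum_{j\in B_{t'}}\mathbb EV_{ji}^2=\sum_{i\in B_t}\sum_{j\in B_{t'}}(P_{t'-1}\cdots P_{t+1})(j,i).$$

The last inner sum is the probability that a particle placed at $i$ just after step $t$ enters the gate $t'$. Whenever the particle enters a final gate, it stops forever with probability at least $1/2$. So it enters at most 2 final gates on average. Hence $\sum_{t'>t}q_{tt'}\le4$, where the sum is over final gates.

Summing over pairs of final gates, we obtain $\mathbb E\varphi(Z^2)\le\tau b+\tau^2\alpha+8\tau b$.

*Proof for $U(n)$.* Take $\tau=n$ and $Y_j=iE_{jj}$. Then $\Pi_DZ=0$, so (A2) follows from Lemma 3.2. By symmetry,
$$\varphi(Z^2)=nb+n(n-1)\,q(E_{22}),\qquad\text{where } q(M)=\varphi\bigl(\pi(E_{11})^2\pi(M)^2\bigr).$$

Restrict $q$ to Hermitian matrices $M$ supported on the coordinates $2,\dots,n$. It is a nonnegative quadratic form, invariant under $U(n-1)$. So it equals $\alpha\operatorname{tr}M^2$ on traceless $M$, for some $\alpha\ge0$. Also, the traceless matrices are $q$-orthogonal to $I'=\sum_{j\ge2}E_{jj}$.

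The sum of $q$ over an orthonormal basis of all Hermitian $n\times n$ matrices is $a\kappa=n(n+1)a^2$, and each term is nonnegative. Hence $\alpha\bigl((n-1)^2-1\bigr)\le n(n+1)a^2$, that is, $\alpha\le(1+C/n)a^2$.

Since $\sum\lambda_j=0$, we have $\pi(I')=-\pi(E_{11})$, so $q(I')=b$. Decomposing $E_{22}$ into its traceless part and $I'/(n-1)$ gives $q(E_{22})\le\alpha+b/(n-1)^2$. Thus $\varphi(Z^2)\le n^2\alpha+2nb$. ∎

**Proposition 6.3.** *Let $n$ be sufficiently large, and let $\mathcal N$ be a concatenation of $145$ mixing networks. If $\pi$ has level $k$, then*
$$\|\pi(\mathcal N)\|^2\le C\Bigl(\frac1n+\frac1k\Bigr).$$

*Proof.* Let $W$ be the output of the first 144 networks, and $U$ that of the last one. By Corollary 5.2 and Lemma 6.2, assumptions (A1) and (A2) hold with $\varepsilon=n^{-9}$.

Take $z=\tau a$, which equals $\varphi(Z)$. Then $R=N\kappa/a\le2n^4$, so $\varepsilon(R^2+2R)\le8/n$. By Lemmas 6.2 and 6.1,
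$$z^{-2}\,\mathbb E\varphi\bigl((Z-z)^2\bigr)=\frac{\mathbb E\varphi(Z^2)}{\tau^2a^2}-1\le\frac Cn+\frac{9b}{\tau a^2}\le\frac Cn+\frac Ck .$$
Now apply Proposition 1.2. ∎

## 7. The spectral gap

**Theorem 7.1.** *There is an absolute constant $c\in(0,1]$ with the following property. For $G=SO(n)$, $n\ge3$, or $G=U(n)$, $n\ge2$, and for every network $\mathcal N$,*
$$s(\mathcal N)\le\Lambda(\mathcal N)\le\max\bigl(s(\mathcal N),1/n\bigr)^c .$$
*In particular,*
$$\tfrac c2\bigl(1-s(\mathcal N)\bigr)\le1-\Lambda(\mathcal N)\le1-s(\mathcal N).$$

*Proof.* The lower bound on $\Lambda$ is (3.2). For the upper bound we may assume that $\mathcal N$ consists of pairs, by §3.2, and that $s<1$.

Step 1. There is an absolute $c_0>0$ such that every concatenation of 145 mixing networks has $\Lambda\le n^{-c_0}$.

Indeed, for large $n$, use Proposition 5.1 when $k\le n^{1/6}$ and Proposition 6.3 when $k>n^{1/6}$. This gives $\Lambda^2\le Cn^{-1/6}$. The finitely many remaining values of $n$ are covered by Proposition 3.4.

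Step 2. Put $\bar s=\max(s,1/n)$ and
$$r=\Bigl\lceil\frac{\log n}{2\log(1/\bar s)}\Bigr\rceil\le\frac{3\log n}{2\log(1/\bar s)} .$$
Let $\mathcal K$ consist of $\mathcal N$ followed by its reversal, repeated $r$ times. Then $s(\mathcal K)=s^{2r}\le1/n$, so $\mathcal K$ is mixing. Also $\pi(\mathcal K)=(\pi(\mathcal N)^*\pi(\mathcal N))^r$. Step 1, applied to 145 copies of $\mathcal K$, gives
$$\Lambda(\mathcal N)^{290r}\le n^{-c_0}.$$
Hence $\Lambda(\mathcal N)\le\bar s^{\,c}$ with $c=\min(c_0/435,1)$.

The last claim follows from $1-\bar s^{\,c}\ge c(1-\bar s)\ge c(1-s)/2$. ∎

**Corollary 7.2.** *Let $s=s(\mathcal N)<1$ and $0<\varepsilon<1$. Let $U$ be the output of at least $C(1-s)^{-1}\log(1/\varepsilon)$ repetitions of $\mathcal N$. Then every monomial in the entries of $U$ and $\bar U$, of any degree, has mean within $\varepsilon$ of its Haar mean.*

*Proof.* A monomial is a matrix coefficient of a tensor representation between two unit vectors. So the difference of the two means is at most the value of $\Lambda$ for the repeated network. By Theorem 7.1 this is at most $\varepsilon$. ∎

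For example, one period of the brickwork applies first the gates $\{1,2\},\{3,4\},\dots$ and then the gates $\{2,3\},\{4,5\},\dots$. The two layers give projections whose sum is $2-\Delta/2$, where $\Delta$ is the Laplacian of the path. Hence $s=\cos(\pi/n)$, and the gap on the whole group has order $n^{-2}$.

Moments of degree $j$ have natural size $n^{-j/2}$. By Corollary 7.2, they are correct up to $o(n^{-j/2})$ at depth $O(j\,n^2\log n)$. The depth obtained for this purpose in [S+] is of order $j\,n^3\log^3n$.

Now let $n=2^d$, and label the coordinates by binary words of length $d$. The *butterfly* has $d$ layers. Layer $j$ consists of all pairs of words that differ only in position $j$. For $SO(n)$, its output is a random butterfly matrix with independent angles; compare [T].

**Corollary 7.3.** *For the butterfly with $d\ge2$,*
$$3^{-d}-3\cdot4^{-d}\le\Lambda\le n^{-c}.$$

*Proof.* Here $P=J$, so $s=0$, and the upper bound follows from Theorem 7.1.

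Exactly one path through the butterfly joins a given input to a given output. So $\mathbb E|U_{11}|^4=(\mathbb E\xi_1^2)^d\ge3^{-d}$. The Haar mean of $|U_{11}|^4$ is at most $3/n^2$. As in Corollary 7.2, the difference of these means is at most $\Lambda$. ∎

Thus one butterfly, with only $\frac n2\log_2n$ rotations, contracts all nontrivial representations by a power of $n$. The lower bound shows that the term $1/n$ in Theorem 7.1 cannot be replaced by anything superpolynomially small.

Finally, we turn to random schedules. Give each block $B$ a rate $w_B\ge0$. Let $\gamma_G$ be the spectral gap of $\sum_Bw_B(1-\Pi_B)$ on $L^2(G)$, and let $\gamma_1$ be that of $\sum_Bw_B(1-P_B)$ on $\mathbb R^n$.

**Corollary 7.4.** *For all rates, $\frac c6\,\gamma_1\le\gamma_G\le\gamma_1$.*

*Proof.* The upper bound follows from (3.1), so assume $\gamma_1>0$. Let each block ring at rate $w_B$, and let $\mathcal N_T$ be the random network of the blocks that ring up to time $T$.

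For a vector $v$ with zero sum, let $v_T$ be its image under the one-particle matrix of $\mathcal N_T$. Each $P_B$ is an orthogonal projection, so
$$\frac d{dT}\,\mathbb E\|v_T\|^2=-\mathbb E\Bigl\langle\sum_Bw_B(1-P_B)v_T,\,v_T\Bigr\rangle\le-\gamma_1\,\mathbb E\|v_T\|^2 .$$
Summing over an orthonormal basis gives $\mathbb E\,s(\mathcal N_T)^2\le ne^{-\gamma_1T}$.

Take $T=3\gamma_1^{-1}\log n$. Then $\mathbb E\max(s,1/n)^2\le2n^{-2}\le1/n$. By Theorem 7.1 and Jensen's inequality,
$$e^{-T\gamma_G}=\sup_\pi\|\mathbb E\,\pi(\mathcal N_T)\|\le\mathbb E\,\Lambda(\mathcal N_T)\le n^{-c/2}.$$
This is the lower bound. ∎

**Remark 7.5.** For $U(n)$, the conjecture of [AP] asserts that $\gamma_G$ equals a two-particle gap $\gamma_2$, which satisfies $\gamma_G\le\gamma_2\le\gamma_1$. Corollary 7.4 therefore gives $\gamma_G\ge\frac c6\gamma_2$ for every weighted hypergraph. Blocks of size one, which are allowed in [AP], leave $\gamma_1$ unchanged and can only increase $\gamma_G$.

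Some constant is unavoidable in the comparison with one particle. For equal rates on all pairs, the formulas of [AP] give $\gamma_G/\gamma_1=2(n+1)/(3n)$.
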